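\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\clip}{clip}
\DeclareMathOperator{\Comp}{Comp}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Computational Freiman--Ruzsa and Gowers inverse theorems]{Computational Freiman--Ruzsa and Gowers inverse theorems with polynomial bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

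\begin{abstract}
We show that the structure detected by a Gowers norm of any order can be learned in fully polynomial time. Let $G$ be a finite abelian group or a permutation group, described by $n$ bits. Given query access to a bounded function $f$ on $G$, our algorithm runs in time $(n/\eps)^{O_k(1)}$ and returns a circuit for a bounded function $g$ with $\|f-g\|_{U^k}\le\eps$. As consequences, $f$ correlates with a polynomial-size circuit at the optimal level $\|f\|_{U^k}^{2^k/(k+1)}-\eps$, and polynomials of any fixed degree over $\F_2$ are agnostically learnable in time $\poly(n,1/\eps)$. We also give a $\poly(n,K)$-time algorithm which, given a symmetric set $A\subseteq G$ with $|A^3|\le K|A|$, returns a membership circuit for a subset of $A^9$ that contains almost all of $A$.

The structured objects in these results are circuits, rather than polynomials or cosets. In exchange, the bounds are polynomial in settings where no polynomial structure theorem is known. The proofs use neither an inverse theorem nor the Polynomial Freiman--Ruzsa theorem.
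\end{abstract}

\maketitle

\section{Introduction}

Two families of theorems in additive combinatorics turn approximate structure into exact structure. Inverse theorems for the Gowers norms say that a bounded function with large $U^k$ norm correlates with a polynomial phase, or with a generalization of one. Freiman-type theorems say that a set which grows slowly under the group operation is controlled by a subgroup or a progression. Over $\F_2^n$, the Polynomial Freiman--Ruzsa (PFR) theorem of Gowers, Green, Manners and Tao \cite{GGMT} gives polynomial bounds for the second statement, and for the first when $k=3$.

In applications to computer science the structure has to be found. For $k=2$ this is the Goldreich--Levin algorithm \cite{GL,KM}, extended to abelian groups in \cite{AGS}. Quadratic versions were given in \cite{TW,BRTW} and a cubic version in \cite{KLT}, all with running time polynomial in $n$ at fixed accuracy. Castro-Silva, Bri\"et, Arunachalam, Dutt and Gur \cite{CBADG} find a quadratic phase whose correlation is within $\eps$ of the best in time $(1/\eps)^{O(\log(1/\eps))}\poly(n)$. They use it to find the PFR subspace of a set of doubling $K$ in time $2^{O(K)}\poly(n)$. Arunachalam, Dutt, Grewal and Gupte \cite{ADGG} then reached time $\poly(n,K)$ by making the proof of PFR algorithmic. They deduced a fully polynomial quadratic decomposition and an improper agnostic learner for quadratic polynomials.

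This route can go no further than the underlying structure theorems. A polynomial inverse theorem for $U^4(\F_p^n)$ was proved only very recently, by Green and Peluse \cite{GP}. In higher orders the best published bounds are quasipolynomial, in high characteristic \cite{Mil} and over the integers \cite{LSS}. For integer sets of small doubling, Sanders's bounds \cite{San} are quasipolynomial, and the structure theorem for approximate subgroups of general groups \cite{BGT} has no explicit bounds.

Many applications only need a short description of the structure that can be evaluated quickly. We show that such a description exists, and can be found in polynomial time, in every order and in a wide class of groups.

\subsection{Learning in the Gowers norms}

Call a finite group $G$ \emph{explicit} if it is given in one of two ways: as $\Z_{m_1}\times\dots\times\Z_{m_r}$ with the moduli written in binary, or as a permutation group by a list of generators. We write $n$ for the length of this description. For $f:G\to\R$ and $k\ge1$, the Gowers norm is defined by
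\[
\|f\|_{U^k}^{2^k}=\E\prod_{\omega\in\{0,1\}^k}f(r_{1,\omega_1}r_{2,\omega_2}\cdots r_{k,\omega_k}),
\]
where the $2k$ elements $r_{j,b}\in G$ are uniform and independent. On an abelian group this is the usual definition. Our main result is the following.

\begin{theorem}[Learning in $U^k$]\label{thm:main}
For every $k\ge1$ there is a randomized algorithm with the following guarantee. Given an explicit group $G$, parameters $\eps,\delta\in(0,1/2]$ and query access to $f:G\to[-1,1]$, it outputs a circuit computing a function $g:G\to[-1,1]$. With probability at least $1-\delta$,
\[
\|f-g\|_{U^k}\le\eps\qquad\text{and}\qquad \langle f,\sgn g\rangle\ge\|g\|_1-\eps .
\]
The queries are nonadaptive, and the running time is $(n/\eps)^{O_k(1)}\log^2(1/\delta)$.
\end{theorem}

The circuit is an ordinary Boolean circuit, with no access to $f$. The exponent $O_k(1)$ in our proof is $2^{O(k^2)}$. A complex function can be handled by treating its real and imaginary parts separately. We know of no earlier algorithm that is polynomial in $1/\eps$ for $k\ge4$ on $\F_2^n$, or for $k=3$ on cyclic groups.

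Theorem~\ref{thm:main} gives an inverse theorem in which small circuits take the place of polynomial phases, and the exponent is sharp.

\begin{theorem}[Computational inverse theorem]\label{thm:inverse}
Given query access to $f:G\to[-1,1]$ on an explicit group, one can find in time $(n/\eps)^{O_k(1)}$ a circuit $h:G\to\{-1,1\}$ such that, with probability at least $2/3$,
\[
\langle f,h\rangle\ge\|f\|_{U^k}^{2^k/(k+1)}-\eps .
\]
\end{theorem}

If $f$ is the indicator of a subgroup of index $m$ in an abelian group, then $\|f\|_{U^k}^{2^k/(k+1)}=1/m$, and no function bounded by $1$ has correlation above $1/m$ with $f$. So the exponent cannot be lowered. The theorem also shows that a function which is unpredictable for polynomial-size circuits has negligible Gowers norms of every fixed order.

The next result is a Goldreich--Levin theorem in every degree, in the improper sense of learning theory. It loses only an additive $\eps$.

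\begin{theorem}[Agnostic learning of polynomials]\label{thm:agnostic}
Given query access to $f:G\to[-1,1]$ on an explicit abelian group, one can find in time $(n/\eps)^{O_d(1)}$ a circuit $h:G\to\{-1,1\}$ such that, with probability at least $2/3$,
\[
\langle f,h\rangle\ge\big|\E_{x}f(x)e^{2\pi iP(x)}\big|-\eps
\]
for every polynomial map $P:G\to\R/\Z$ of degree at most $d$.
\end{theorem}

In particular, given any $F:\F_2^n\to\F_2$, we find in time $(n/\eps)^{O_d(1)}$ a circuit whose distance from $F$ exceeds the distance from $F$ to the Reed--Muller code of order $d$ by at most $\eps$. The case $d=2$ is due to \cite{ADGG}.

\subsection{A computational Freiman--Ruzsa theorem}

The same idea applies to sparse sets. We use the access model of \cite{CBADG}: the algorithm may draw uniform samples from $A$ and ask whether a given element lies in $A$.

\begin{theorem}[Computational Freiman--Ruzsa theorem]\label{thm:freiman}
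Let $G$ be an explicit group and let $A\subseteq G$ satisfy $1\in A=A^{-1}$ and $|A^3|\le K|A|$. Given $K$ and sample and query access to $A$, one can find in time $\poly(n,K,1/\eps)$ a circuit deciding membership in a set $B$ such that, with probability at least $2/3$,
\[
B\subseteq A^9\qquad\text{and}\qquad|A\setminus B|\le\eps|A| .
\]
Moreover, some set $B$ with $A\subseteq B\subseteq A^9$ has a membership circuit of size $\poly(n,K)$.
\end{theorem}

Here $|B|\le|A^9|\le K^7|A|$. The theorem applies to the symmetric group and, by reducing modulo a large number, to sets of integers. In $\F_2^n$, PFR provides a set of comparable size that is a union of few cosets. For $K=1$ we recover the fact that membership in a permutation group can be decided in polynomial time.

\subsection{Further algorithms for approximate structure}

Three more results follow from our methods.
\begin{itemize}
\item Polynomial-weight majorities of bounded-degree polynomials over $\F_2$, and unions of polynomially many varieties of bounded degree, are learnable with queries in polynomial time (Corollary~\ref{cor:pac}). This extends Jackson's theorem on DNF formulas \cite{Jac} to every degree.
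\item On \emph{every} finite group, the bounded functions have an $\eps$-net in $U^k$ whose logarithmic size is polynomial in $\log|G|$ and $1/\eps$ (Corollary~\ref{cor:entropy}).
\item A map into $\F_2^m$ that respects a fraction $\alpha$ of all $k$-dimensional cubes agrees with an efficiently computable circuit on a fraction $\alpha-\eps$ of its inputs (Theorem~\ref{thm:maps}).
\end{itemize}

None of our algorithms outputs a polynomial or a coset. Our theorems therefore do not replace the proper algorithms of \cite{CBADG,ADGG}. Nor do they prove the polynomial inverse conjecture, or PFR over the integers.

\subsection{Compressing translates}

The standard self-corrector for polynomials \cite{AKKLR} predicts $f(z)$ by the product of the values of $f$ at the other vertices of a random cube through $z$. Its average correlation with $f$ is a power of the Gowers norm. It is not a learning algorithm, because its queries depend on $z$.

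One face of the cube can be fixed in advance. On the opposite face the corrector reads a translate $y\mapsto f(yx)$, where $x$ depends on $z$. We cannot store all translates, but we only need them up to a small error in a weak seminorm. This seminorm has two properties. It is translation invariant. And, by induction on $k$, any bounded function can be compressed in it to polynomially many bits, using queries that do not depend on the function. So we walk from the identity to $x$ one generator at a time, and compress after each step. Invariance makes the errors add, and compression keeps the description from growing.

Several ingredients are familiar. The compression step is the weak regularity or boosting argument of \cite{FK,TTV}, and the use of the sign of the current hypothesis follows \cite{KK}. Describing the translates of a function by fixed functions with coefficients of lower order is the idea behind Tao's uniformly almost periodic functions \cite{Tao}, and is related to the spectral methods of \cite{CGS}. Updating a small state along the letters of the input is how weighted automata are learned \cite{BBBKV}. A different route from property tests to agnostic learning is taken in \cite{CIKK}. For Theorem~\ref{thm:freiman} we combine compression with Sims's sifting procedure \cite{Ser} and with ridge leverage scores, as used in \cite{CMP}.

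\subsection{Structure of the paper}
Section~\ref{sec:prelim} introduces coordinates on groups and the invariant seminorm. Section~\ref{sec:dual} contains the main algorithm, which learns dual functions. Section~\ref{sec:main} deduces Theorem~\ref{thm:main} and its corollaries. Section~\ref{sec:freiman} proves the Freiman-type theorems.

\subsection{Notation}
A function is \emph{1-bounded} if it takes values in $[-1,1]$. We write $\langle f,g\rangle=\E_{x\in G}f(x)g(x)$, and $\|\cdot\|_p$ is normalized in the same way. Translation is $T_af(y)=f(ya)$, so that $T_sT_a=T_{sa}$. We let $\clip(t)$ be the point of $[-1,1]$ nearest to $t$, and we put $\sgn 0=1$. A query returns a requested number of binary digits of a value, truncated towards zero. Algorithms may draw uniform integers from any given range.

\section{Groups, cubes and an invariant seminorm}\label{sec:prelim}

\subsection{Coordinates and towers}

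We use two properties of explicit groups.

\begin{definition}
\emph{Coordinates of length $n$} on a finite group $G$ consist of elements $e_1,\dots,e_n$ and a map $x\mapsto(x_1,\dots,x_n)\in\{0,1\}^n$ such that $x=e_n^{x_n}\cdots e_1^{x_1}$ for all $x\in G$.

A \emph{tower of height $n$} is a sequence of subsets $G=N_0,N_1,\dots,N_n=\{1\}$ such that each $N_{i-1}$ is covered by at most $n$ sets $P$ with $P^{-1}P\subseteq N_i$.

These are \emph{efficient} if the following take time $\poly(n)$: multiplying, inverting and drawing a uniform element; and, respectively, computing the $e_i$ and the coordinate map, or testing membership in each $N_i$.
\end{definition}

\begin{lemma}\label{lem:coord}
An explicit group has efficient coordinates and an efficient tower, of size polynomial in the length of its description. Every finite group $G\ne\{1\}$ has coordinates of length $\lceil2\log_2|G|\rceil$.
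\end{lemma}

\begin{proof}
On $\Z_m$, binary expansion gives coordinates. For a tower, let $2^b\ge m$ and let $N_j$ be the image of the integers of absolute value less than $2^{b-j}$. Then $N_{j-1}$ is covered by four runs of $2^{b-j}$ consecutive integers, and differences within a run lie in $N_j$. In a product of cyclic groups we treat the factors one after another.

For a permutation group, the Schreier--Sims algorithm \cite{Ser} computes the chain of pointwise stabilizers and a transversal at each level. The chain is a tower. Each element is a unique product of one representative per level, and sifting finds this product. Listing all representatives in order gives coordinates, and choosing them at random gives a uniform element.

The last claim is a standard greedy argument \cite{BE}. If $C\subseteq G$ misses a fraction $\beta$ of $G$, then $C\cup eC$ misses a fraction $\beta^2$ on average over $e$. Starting from $C=\{1\}$, after $n$ steps we miss a fraction at most $\exp(-2^n/|G|)$. This is less than $1/|G|$ once $2^n\ge|G|^2$.
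\end{proof}

From now on $n$ denotes the length of efficient coordinates, or the height of an efficient tower. Theorem~\ref{thm:freiman} uses only the tower, and all other results use only the coordinates.

\subsection{Cubes and dual functions}

A \emph{random $k$-cube} is the family $y_\omega=r_{1,\omega_1}\cdots r_{k,\omega_k}$, for $\omega\in\{0,1\}^k$, with the $r_{j,b}$ uniform and independent. Thus $\|f\|_{U^k}$ is the box norm of the function $(r_1,\dots,r_k)\mapsto f(r_1\cdots r_k)$. By the standard theory of box norms \cite[Appendix~B]{GT}, it is a seminorm, it is at most $\|f\|_\infty$, and it satisfies the Gowers--Cauchy--Schwarz inequality
\begin{equation}\label{eq:gcs}
\Big|\E\prod_{\omega}f_\omega(y_\omega)\Big|\le\prod_\omega\|f_\omega\|_{U^k}.
\end{equation}
Absorbing $s$ into $r_{k,0}$ and $r_{k,1}$ shows that $\|T_sf\|_{U^k}=\|f\|_{U^k}$.

The \emph{dual function} of $f$ is
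\[
\D_kf(z)=\E\Big[\prod_{\omega\ne0}f(y_\omega)\;\Big|\;y_0=z\Big].
\]
It satisfies $\langle f,\D_kf\rangle=\|f\|_{U^k}^{2^k}$. If $f$ is 1-bounded, then $|\langle g,\D_kf\rangle|\le\|g\|_{U^k}$ for all $g$, by \eqref{eq:gcs}.

\subsection{The relative seminorm}

For a 1-bounded function $f$, define
\[
\|w\|_{f,k}=\Big(\E_{a\in G}\|w\cdot T_af\|_{U^k}^{2^k}\Big)^{1/2^k}.
\]
This is a seminorm in $w$, by Minkowski's inequality. Since $T_sw\cdot T_af=T_s(w\cdot T_{s^{-1}a}f)$, it is translation invariant:
\begin{equation}\label{eq:inv}
\|T_sw\|_{f,k}=\|w\|_{f,k}\qquad\text{for all }s\in G.
\end{equation}
The next lemma shows that approximations to the translates of $f$ in this seminorm are enough to compute $\D_{k+1}f$.

\begin{lemma}[Substitution]\label{lem:subst}
Let $f$, $g$ and $u_x$, for $x\in G$, be 1-bounded. Let $(y_\omega)$ be a random $k$-cube, and let $x,a\in G$ be uniform, all independent. Then
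\[
\Big|\E\Big[g(y_0x)f(y_0a)\prod_{\omega\ne0}u_x(y_\omega)f(y_\omega a)\Big]-\langle g,\D_{k+1}f\rangle\Big|\le2^k\,\E_x\|u_x-T_xf\|_{f,k}.
\]
\end{lemma}

\begin{proof}
The points $y_\omega x$ and $y_\omega a$ form a random $(k+1)$-cube with base vertex $y_0x$. So the expectation equals $\langle g,\D_{k+1}f\rangle$ when $u_x=T_xf$. In general, replace the $2^k-1$ copies of $u_x$ by $T_xf$, one at a time. For fixed $x$ and $a$, one replacement changes the average over the cube by an expression of the form \eqref{eq:gcs}. One entry of that expression is $(u_x-T_xf)\cdot T_af$, and the others are 1-bounded. Its average over $a$ is therefore at most $\|u_x-T_xf\|_{f,k}$ in absolute value, by H\"older's inequality.
\end{proof}

\section{Learning dual functions}\label{sec:dual}

The induction needs control over both the queries and the size of the hypothesis.

\begin{definition}[Learner]
A \emph{learner} draws a random \emph{seed} $\rho$, which determines a set $Q(\rho)\subseteq G$. Its \emph{table} on a 1-bounded function $f$ consists of a prescribed number of digits of $f(q)$, for each $q\in Q(\rho)$. From the seed, the table and a point $z\in G$, a deterministic algorithm computes a dyadic rational $h(z)\in[-1,1]$. The function $h$ is the \emph{output} of the learner on $f$.

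The learner has \emph{cost} $T$ if the table has at most $T$ bits, and if drawing $\rho$, listing $Q(\rho)$ and computing $h(z)$ each take time at most $T$.
\end{definition}

The description of $h$ has size $O(T)$, however complicated $f$ is. The goal of this section is the following result, in which the expectation is over the seed.

\begin{theorem}[Learning dual functions]\label{thm:dual}
For all $k\ge1$ and $\eta\in(0,1/2]$ there is a learner of cost at most $(n/\eta)^{C_k}$, where $C_k=2^{O(k^2)}$, whose output $h$ on any 1-bounded function $f$ satisfies
\[
\|\E h-\D_kf\|_1\le\eta .
\]
\end{theorem}

We call this the learner of \emph{order} $k$ and \emph{accuracy} $\eta$. Its output satisfies
\begin{equation}\label{eq:weak}
\E\langle f,h\rangle\ge\|f\|_{U^k}^{2^k}-\eta .
\end{equation}

\subsection{Compressing one function}

We begin with the usual energy decrement. Throughout, $\gamma\le1/2$ is a power of two and $M=\gamma^{-2}$.

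\begin{lemma}[Boosting]\label{lem:boost}
Let $u$ and $\psi_0,\dots,\psi_{M-1}$ be 1-bounded. Put
\[
v_0=0,\qquad v_{t+1}=\clip(v_t+\gamma\psi_t),\qquad w_t=(u-v_t)/2 .
\]
Then $\frac1M\sum_{t<M}\langle w_t,\psi_t\rangle\le\gamma/2$.
\end{lemma}

\begin{proof}
Clipping does not increase the distance to $u$, so
\[
\|u-v_{t+1}\|_2^2\le\|u-v_t\|_2^2-4\gamma\langle w_t,\psi_t\rangle+\gamma^2 .
\]
Summing over $t$ gives $4\gamma\sum_t\langle w_t,\psi_t\rangle\le1+M\gamma^2=2$.
\end{proof}

Assume now that Theorem~\ref{thm:dual} holds for some $k$. Let $\mathcal L$ be the learner of order $k$ and accuracy $\gamma$, and let $T$ be its cost. Fix a 1-bounded function $f$ whose values have $b$ binary digits. In this subsection and the next, ``polynomial'' means $(MTbn)^{O(1)}$, with an exponent that does not depend on $k$.

A \emph{compression seed} $\sigma$ consists of uniform elements $a_0,\dots,a_{M-1}\in G$, seeds $\rho_0,\dots,\rho_{M-1}$ for $\mathcal L$, and a uniform index $\tau\in\{0,\dots,M-1\}$, all independent. Write
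\[
A(\sigma)=\{a_0,\dots,a_{M-1}\},\qquad Q(\sigma)=Q(\rho_0)\cup\dots\cup Q(\rho_{M-1}).
\]
Given a 1-bounded function $u$, run the iteration of Lemma~\ref{lem:boost} with
\[
\psi_t=c_t\cdot T_{a_t}f,
\]
where $c_t$ is the output of $\mathcal L$, with seed $\rho_t$, on the 1-bounded function $w_t\cdot T_{a_t}f$. Define $\Comp_\sigma(u)=v_\tau$. The \emph{record} of $u$ is the list of the $M$ tables used by $\mathcal L$. It has at most $MT$ bits.

\begin{lemma}[Compression]\label{lem:comp}
Let $u$ be 1-bounded.
\begin{enumerate}
\item[(a)] We have $\E_\sigma\|u-\Comp_\sigma(u)\|_{f,k}\le3\gamma^{1/2^k}$.
\item[(b)] For $y\in G$, the value $\Comp_\sigma(u)(y)$ can be computed in polynomial time from $y$, $\sigma$, the record, and the values of $f$ on $yA(\sigma)$. It is a dyadic rational with at most $T+b+\log_2(1/\gamma)$ digits.
\item[(c)] If the values of $u$ have polynomially many digits, then the record can be computed in polynomial time from $\sigma$, the values of $u$ on $Q(\sigma)$, and the values of $f$ on $Q(\sigma)A(\sigma)$.
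\end{enumerate}
\end{lemma}

\begin{proof}
The pair $(a_t,\rho_t)$ is independent of $w_t$. Hence \eqref{eq:weak} gives
\[
\E\langle w_t,\psi_t\rangle=\E\langle w_t\cdot T_{a_t}f,\,c_t\rangle\ge\E\|w_t\|_{f,k}^{2^k}-\gamma .
\]
By Lemma~\ref{lem:boost}, $\E\|w_\tau\|_{f,k}^{2^k}\le3\gamma/2$. Since $u-v_\tau=2w_\tau$, part (a) follows from Jensen's inequality.

For (b), compute each $c_t(y)$ from its seed and table, and apply the recursion
\[
v_{t+1}(y)=\clip\big(v_t(y)+\gamma\,c_t(y)f(ya_t)\big).
\]
For (c), compute the tables in order. The table at time $t$ needs $u(q)$, $v_t(q)$ and $f(qa_t)$ for $q\in Q(\rho_t)$. The values $v_t(q)$ come from the earlier tables, as in (b).
\end{proof}

\subsection{Compressing all translates}

Draw independent compression seeds $\sigma_1,\dots,\sigma_n$. Write $A_i=A(\sigma_i)$ and $Q_i=Q(\sigma_i)$, and put $A_0=\{1\}$. For $x\in G$ with coordinates $(x_1,\dots,x_n)$, define
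\[
u_{x,0}=f,\qquad u_{x,i}=\Comp_{\sigma_i}\big(T_{e_i^{x_i}}u_{x,i-1}\big),\qquad u_x=u_{x,n}.
\]
These functions are 1-bounded. The point of the construction is that one small set of queries serves for every $x$.

\begin{proposition}[All translates from one table]\label{prop:translates}
For every $x\in G$,
\[
\E\|u_x-T_xf\|_{f,k}\le3n\gamma^{1/2^k}.
\]
Moreover, let
\[
S=\bigcup_{i=1}^n\big(Q_iA_i\,\cup\,Q_i\{1,e_i\}A_{i-1}\big).
\]
Then $u_x(y)$ can be computed in polynomial time from $x$, $y$, the seeds, and the values of $f$ on $S\cup yA_n$.
\end{proposition}

\begin{proof}
Write $s_i=e_i^{x_i}$ and $p_i=s_i\cdots s_1$, so that $p_0=1$ and $p_n=x$. By the triangle inequality and \eqref{eq:inv},
\[
\|u_{x,i}-T_{p_i}f\|_{f,k}\le\|u_{x,i}-T_{s_i}u_{x,i-1}\|_{f,k}+\|u_{x,i-1}-T_{p_{i-1}}f\|_{f,k}.
\]
The seed $\sigma_i$ is independent of $u_{x,i-1}$. So the first term on the right has expectation at most $3\gamma^{1/2^k}$, by Lemma~\ref{lem:comp}(a). Summing over $i$ proves the bound.

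Given $x$, we compute the $n$ records one after another. By Lemma~\ref{lem:comp}(c), the $i$th record needs $f$ on $Q_iA_i$ and $u_{x,i-1}$ on $Q_is_i$. By Lemma~\ref{lem:comp}(b), the latter values can be computed from the $(i-1)$st record and the values of $f$ on $Q_is_iA_{i-1}$. For $i=1$ they are values of $f$ itself. All these points lie in $S$.

Each stage uses only the record of the previous stage. The size of a record and the number of digits in a value do not depend on $i$. Hence the total time is polynomial. Finally, $u_x(y)$ is computed from the last record and the values of $f$ on $yA_n$.
\end{proof}

\subsection{The induction}

\begin{proof}[Proof of Theorem~\ref{thm:dual}]
For $k=1$, the dual function is the constant $\E f$. Draw a uniform $y\in G$ and output the constant $f(y)$, truncated to within $\eta$.

Suppose that the theorem holds for $k$. We construct the learner of order $k+1$ and accuracy $\eta$. Truncate $f$ to $b=\lceil\log_2(2^{k+2}/\eta)\rceil$ digits. This changes $\D_{k+1}f$ by at most $\eta/2$ at every point, so it suffices to reach accuracy $\eta/2$ for the truncated function, which we still call $f$. Let $\gamma$ be the largest power of two with
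\[
2^k\cdot3n\gamma^{1/2^k}\le\eta/2 .
\]
The learner is as follows.
\begin{enumerate}
\item The seed consists of $\sigma_1,\dots,\sigma_n$, a random $k$-cube $(y_\omega)$ and a uniform element $a\in G$, all independent.
\item The queries are the points of $S$ and of the sets $y_\omega(A_n\cup\{a\})$.
\item On input $z$, put $x=y_0^{-1}z$ and return
\[
h(z)=f(y_0a)\prod_{\omega\ne0}u_x(y_\omega)f(y_\omega a).
\]
\end{enumerate}
By Proposition~\ref{prop:translates}, $h(z)$ can be computed from the seed and the table.

Let $g$ be any 1-bounded function. Fix $\sigma_1,\dots,\sigma_n$, and with them the family $(u_x)$. After the substitution $z=y_0x$, the average of $\langle g,h\rangle$ over the cube and $a$ is the expectation in Lemma~\ref{lem:subst}. Averaging over the $\sigma_i$ and using Proposition~\ref{prop:translates}, we get
\[
|\langle g,\E h-\D_{k+1}f\rangle|\le2^k\cdot3n\gamma^{1/2^k}\le\eta/2 .
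\]
Taking $g=\sgn(\E h-\D_{k+1}f)$ gives the required accuracy.

The cost is $(2^kMTbn)^{O(1)}$, where $M=\gamma^{-2}$, $T\le(n/\gamma)^{C_k}$ and $1/\gamma\le(n/\eta)^{2^{O(k)}}$. So we may take $C_{k+1}\le2^{O(k)}C_k$, which gives $C_k=2^{O(k^2)}$.
\end{proof}

\section{Learning in the Gowers norms and its corollaries}\label{sec:main}

\subsection{The decomposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Truncate $f$ to within $\eps/2$. It then suffices to find $g$ with
\begin{equation}\label{eq:goal}
\|f-g\|_{U^k}\le\eps/2\qquad\text{and}\qquad|\langle f-g,\sgn g\rangle|\le\eps/2,
\end{equation}
since $\langle g,\sgn g\rangle=\|g\|_1$. Let $\theta=(\eps/4)^{2^k}$, and let $\gamma$ be the largest power of two not exceeding $\theta/12$.

Run the iteration of Lemma~\ref{lem:boost} with $u=f$ and
\[
\psi_t=\tfrac12\big(c_t+w_t(z_t)s_t(z_t)\,s_t\big),\qquad s_t=\sgn v_t .
\]
Here $z_t\in G$ is a fresh uniform point. The function $c_t$ is the output on $w_t$ of the learner of order $k$ and accuracy $\gamma$, with a fresh seed. Put
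\[
Z_t=\|w_t\|_{U^k}^{2^k}+\langle w_t,s_t\rangle^2 .
\]
By \eqref{eq:weak}, $\E\langle w_t,\psi_t\rangle\ge(\E Z_t-\gamma)/2$. For a uniform index $\tau<M$, Lemma~\ref{lem:boost} now gives $\E Z_\tau\le2\gamma\le\theta/6$. Hence $Z_\tau\le\theta/3$ with probability at least $1/2$.

Repeat the whole procedure $\lceil\log_2(2/\delta)\rceil$ times. Each $Z_\tau$ is the mean of a bounded random variable that is computed from a random cube and two random points. By Hoeffding's inequality, $O(\theta^{-2}\log(1/\delta))$ samples per run estimate all of them to within $\theta/3$, except with probability $\delta/2$. Output $g=v_\tau$ from the run with the smallest estimate. With probability at least $1-\delta$ that run has $Z_\tau\le\theta$, which implies \eqref{eq:goal}.

All query points are determined by the random choices, so the algorithm is nonadaptive. The function $g$ can be evaluated from the stored seeds and tables and the numbers $w_t(z_t)s_t(z_t)$. The number of digits in $v_t$ is at most that in $f$, plus the cost of the learner, plus $O(t\log(1/\gamma))$. Hard-wiring these data gives the circuit, and the time bound follows from Theorem~\ref{thm:dual}.
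\end{proof}

\subsection{The inverse theorem and agnostic learning}

\begin{proof}[Proof of Theorem~\ref{thm:inverse}]
Put $p=2^k/(k+1)\ge1$. Apply Theorem~\ref{thm:main} with accuracy $\eps'=\eps/(p+1)$, and let $h=\sgn g$. The $k+1$ vertices $y_\omega$ of a random cube for which $\omega$ has at most one nonzero entry are uniform and independent. Since $g$ is 1-bounded, it follows that $\|g\|_{U^k}^{2^k}\le\|g\|_1^{k+1}$. The map $t\mapsto t^p$ is $p$-Lipschitz on $[0,1]$, so
\[
\langle f,h\rangle\ge\|g\|_1-\eps'\ge\|g\|_{U^k}^p-\eps'\ge\|f\|_{U^k}^p-(p+1)\eps' .\qedhere
\]
\end{proof}

For a polynomial map $P$ of degree at most $d$ on an abelian group, and any function $w$, we have the standard bound
\begin{equation}\label{eq:direct}
\big|\E_xw(x)e^{2\pi iP(x)}\big|\le\|w\|_{U^{d+1}} .
\end{equation}
It holds because multiplication by $e^{2\pi iP}$ preserves the complex $U^{d+1}$ norm, which dominates the mean.

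\begin{proof}[Proof of Theorem~\ref{thm:agnostic}]
Apply Theorem~\ref{thm:main} with $k=d+1$ and accuracy $\eps/2$, and let $h=\sgn g$. By \eqref{eq:direct} with $w=f-g$,
\[
\big|\E_xf(x)e^{2\pi iP(x)}\big|\le\|g\|_1+\eps/2\le\langle f,h\rangle+\eps .\qedhere
\]
\end{proof}

\subsection{Majorities of polynomials and unions of varieties}

Because $g$ is bounded, closeness in $U^k$ can force closeness in $L^1$. The argument below was used for linear phases by Feldman \cite{Fel}.

\begin{corollary}\label{cor:pac}
Suppose that $F:\F_2^n\to\{-1,1\}$ is the sign of a function $\sigma=\sum_j\lambda_j(-1)^{P_j}$, where $\deg P_j\le d$, $\sum_j|\lambda_j|\le s$ and $|\sigma|\ge1$ everywhere. Given $s$ and query access to $F$, one can find in time $(ns/\eps)^{O_d(1)}$ a circuit that, with probability at least $2/3$, agrees with $F$ on a fraction at least $1-\eps$ of the inputs.
\end{corollary}

\begin{proof}
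Find a 1-bounded $g$ with $\|F-g\|_{U^{d+1}}\le\eps/s$. At every point, $F-g$ is zero or has the sign of $\sigma$. So, by \eqref{eq:direct},
\[
\Pr[\sgn g\ne F]\le\|F-g\|_1\le\langle F-g,\sigma\rangle\le\eps .\qedhere
\]
\end{proof}

This covers majorities of $s$ polynomials of degree at most $d$. It also covers a union of sets $V_1,\dots,V_m$, each defined by any number of equations of degree at most $d$. Indeed, each indicator $1_{V_j}$ is an average of phases of degree at most $d$, so we may take $\sigma=2\sum_j1_{V_j}-1$ and $s=2m+1$. Decision trees with $m$ leaves that query such polynomials are a special case.

\subsection{Metric entropy and random samples}

\begin{corollary}\label{cor:entropy}
Let $G\ne\{1\}$ be any finite group and let $\eps\in(0,1/2]$. There is a family $\mathcal F$ of 1-bounded functions with
\[
\log|\mathcal F|\le(\log_2|G|/\eps)^{O_k(1)}
\]
such that every 1-bounded function is within $\eps$ of a member of $\mathcal F$ in $U^k$. Moreover, with probability at least $2/3$, the values of a 1-bounded function $f$ at $(\log_2|G|/\eps)^{O_k(1)}$ independent uniform points determine $f$ up to $\eps$ in $U^k$.
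\end{corollary}

\begin{proof}
Take the coordinates from the last part of Lemma~\ref{lem:coord}, and name each element by its coordinate vector. Run the algorithm of Theorem~\ref{thm:main} with $\delta=1/2$, supplying the group operations by oracles. Its output is described by $(\log_2|G|/\eps)^{O_k(1)}$ bits. Let $\mathcal F$ be the set of all possible outputs.

The second claim follows by minimum distance estimation \cite{Yat}. Let $\theta=\frac12(\eps/4)^{2^k}$, and take $\mathcal F$ for accuracy $\theta$. For $g,g'\in\mathcal F$ let $t_{g,g'}=\D_k((g-g')/2)$. With $O(\theta^{-2}\log|\mathcal F|)$ samples we can estimate all the numbers $\langle f,t_{g,g'}\rangle$ to within $\theta$. Output any $g\in\mathcal F$ whose inner products with all these functions are within $2\theta$ of the estimates. A member $g^*$ with $\|f-g^*\|_{U^k}\le\theta$ qualifies. Therefore
\[
2\|(g-g^*)/2\|_{U^k}^{2^k}=\langle g-g^*,t_{g,g^*}\rangle\le4\theta ,
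\]
and $\|f-g\|_{U^k}\le\theta+\eps/2\le\eps$.
\end{proof}

\section{Proof of the computational Freiman--Ruzsa theorems}\label{sec:freiman}

In Sections~\ref{sec:counting}--\ref{sec:training}, $G$ has an efficient tower $N_0,\dots,N_n$, and $A$ is as in Theorem~\ref{thm:freiman}. We use the standard consequence of Ruzsa's triangle inequality that
\begin{equation}\label{eq:growth}
|A^j|\le K^{j-2}|A|\qquad\text{for }j\ge3;
\end{equation}
see \cite{Toi}. We work in $\R^G$ with the counting inner product $(u,v)=\sum_gu(g)v(g)$ and its norm $\|\cdot\|$. We may assume that $K$ is an integer. Put
\[
\lambda=\frac1{4K^{10}},\qquad\eta=\frac{\lambda}{10n^2}.
\]

The walk from the identity to an input $z$ must now stay inside a bounded power of $A$. We find such a walk by sifting through the tower, and we use a compressed translate to recognize which steps are allowed.

\subsection{Two counting lemmas}\label{sec:counting}

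For $p,q\in G$ define
\[
\phi_p=|A|^{-1/2}1_{Ap},\qquad\Phi_p=\E_{a\in A}\phi_{ap},\qquad\kappa(p,q)=(\Phi_p,\Phi_q).
\]
The vector $\Phi_p$ is nonnegative, has norm at most $1$, and is supported on $A^2p$. Hence
\begin{equation}\label{eq:support}
\kappa(p,q)>0\quad\Longrightarrow\quad pq^{-1}\in A^4 .
\end{equation}
Also, $\kappa(p,q)$ is the probability that $a_1a_2pq^{-1}a_3^{-1}\in A$ for uniform $a_1,a_2,a_3\in A$. So samples and queries estimate it to any inverse-polynomial accuracy. Let $U_s$ be the orthogonal operator $(U_sv)(g)=v(gs^{-1})$. It satisfies $U_s\Phi_p=\Phi_{ps}$.

\begin{lemma}[Packing]\label{lem:packing}
If $x_1,\dots,x_m\in A^{10}$ satisfy $\kappa(x_i,x_j)\le2\lambda$ for all $i\ne j$, then $m\le2K^{10}$.
\end{lemma}

\begin{proof}
The entries of $v=\sum_i\Phi_{x_i}$ sum to $m|A|^{1/2}$, and $v$ is supported on $A^{12}$. By the Cauchy--Schwarz inequality and \eqref{eq:growth}, $\|v\|^2\ge m^2K^{-10}=4\lambda m^2$. On the other hand, $\|v\|^2\le m+2\lambda m^2$.
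\end{proof}

For a set $D\subseteq G$, define $V:\R^D\to\R^G$ by $Vc=\sum_{q\in D}c_q\Phi_q$, and put
\[
\Sigma_D=\eta^2I+VV^*,\qquad\Pi_D=I-\eta^2\Sigma_D^{-1},\qquad\ell_D(p)=(\Phi_p,\Sigma_D^{-1}\Phi_p).
\]
The operator $\Pi_D$ is a regularized projection onto the span of the vectors $\Phi_q$, for $q\in D$. It plays the role of compression.

\begin{lemma}[Compression of sparse translates]\label{lem:leverage}
The following statements hold.
\begin{enumerate}
\item[(a)] The operator $\Pi_D$ has norm at most $1$. If $\ell_D(p)\le1$, then $\|\Phi_p-\Pi_D\Phi_p\|\le\eta$.
\item[(b)] Let $D_1\subseteq D_2\subseteq\cdots$ be subsets of $G$. There are at most $2K^8\eta^{-2}$ indices $t$ for which $D_{t+1}$ contains a point $p\in A^9$ with $\ell_{D_t}(p)>1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\Sigma_D\succeq\eta^2I$, we have $0\preceq\Pi_D\preceq I$, and
\[
\|\Phi_p-\Pi_D\Phi_p\|^2=\eta^4(\Phi_p,\Sigma_D^{-2}\Phi_p)\le\eta^2\ell_D(p).
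\]
This proves (a).

For (b), let $R=|A|^{-1}\sum_{q\in A^{10}}\phi_q\phi_q^*$. Then $\tr R\le K^8$. If $p\in A^9$, the Cauchy--Schwarz inequality gives
\[
\Phi_p\Phi_p^*\preceq\E_{a\in A}\phi_{ap}\phi_{ap}^*\preceq R .
\]
Consider the potential $\tr(\Sigma_D^{-1}R)$. It lies between $0$ and $K^8\eta^{-2}$, and it does not increase when $D$ grows.

Suppose that $p\in A^9$ and $\ell=\ell_D(p)>1$. Then $p\notin D$, because $\Sigma_D\succeq\Phi_p\Phi_p^*$ would imply $\ell\le1$. By the Sherman--Morrison formula, adding $p$ to $D$ lowers the potential by
\[
\frac{(\Sigma_D^{-1}\Phi_p,\,R\,\Sigma_D^{-1}\Phi_p)}{1+\ell}\ge\frac{\ell^2}{1+\ell}\ge\frac12 .\qedhere
\]
\end{proof}

\subsection{Sifting without queries}\label{sec:sift}

A \emph{state} consists of sets $D\ni1$, $X\subseteq A^5$ and $S_1,\dots,S_n\subseteq G$. Each state defines the following procedure, which takes an input $z\in G$.

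Put $p_0=1$ and $\xi_0=\Phi_1$. For $i=1,\dots,n$, do the following.
\begin{enumerate}
\item Find the first $s\in S_i$ such that $(p_{i-1}s)^{-1}z\in N_i$ and, for some $x\in X$, the computed value of $(U_s\xi_{i-1},\Phi_x)$ is at least $\lambda$. If there is no such $s$, reject.
\item Put $p_i=p_{i-1}s$. Compute a vector $\xi_i$ within distance $\eta$ of $\Pi_DU_s\xi_{i-1}$.
\item If the computed value of $\|\xi_i-U_s\xi_{i-1}\|$ exceeds $5n\eta$, reject.
\end{enumerate}
If no stage rejects, accept. All computed values are required to be accurate to within $\eta$.

This can be carried out from a stored table of estimates of $\kappa$. Represent $\xi_{i-1}=Vc$ and $\xi_i=Vc'$ by their coefficient vectors. Let $\Gamma$ and $\Gamma_s$ be the $D\times D$ matrices with entries $\kappa(q,q')$ and $\kappa(q,q's)$. Then
\begin{gather*}
\Pi_DU_sVc=V(\Gamma+\eta^2I)^{-1}\Gamma_sc,\qquad(U_sVc,\Phi_x)=\sum_{q\in D}c_q\,\kappa(qs,x),\\
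\|Vc'-U_sVc\|^2=c'^{\mathsf T}\Gamma c'-2c'^{\mathsf T}\Gamma_sc+c^{\mathsf T}\Gamma c .
\end{gather*}
We compute $c'$ to within Euclidean distance $\eta|D|^{-1/2}$ of $(\Gamma+\eta^2I)^{-1}\Gamma_sc$, and round it to logarithmically many digits. This is accurate enough for step (2), because $\|V\|\le|D|^{1/2}$.

By induction, $\|\xi_i\|\le1+i\eta\le2$. The operator $(\Gamma+\eta^2I)^{-1}V^*$ has norm at most $1/(2\eta)$, so every coefficient vector has norm at most $2/\eta$. Finally, $(\Gamma+\eta^2I)^{-1}$ has norm at most $\eta^{-2}$. It follows that estimates of the entries to within $(\eta/|D|)^{C}$, for an absolute constant $C$, give all the required accuracies. With these estimates hard-wired, the procedure is a circuit of size polynomial in $n$, $K$ and the size of the state.

\begin{lemma}[Soundness]\label{lem:sound}
On every input, each value computed in step (1) differs from $\kappa(p_{i-1}s,x)$ by less than $\lambda$, and every point $p_i$ that is defined lies in $A^9$. In particular, every accepted input lies in $A^9$.
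\end{lemma}

\begin{proof}
If stage $j$ is completed, then $\|\xi_j-U_s\xi_{j-1}\|\le6n\eta$. Since $U_s$ is orthogonal and $U_s\Phi_{p_{j-1}}=\Phi_{p_j}$, these errors add. So $\|\xi_{i-1}-\Phi_{p_{i-1}}\|\le6n^2\eta$ whenever stage $i$ is reached. A value computed in step (1) is therefore within $7n^2\eta<\lambda$ of $\kappa(p_{i-1}s,x)$.

For the element $s$ that is chosen, this gives $\kappa(p_i,x)>0$ for some $x\in X$. By \eqref{eq:support}, $p_i\in A^4X\subseteq A^9$. If $z$ is accepted, then $p_n^{-1}z\in N_n=\{1\}$, so $z=p_n$.
\end{proof}

\subsection{Learning from rejected elements}\label{sec:training}

Suppose that an element $z\in A$ is rejected at stage $i$. Put $r=p_{i-1}^{-1}z$, so that $r\in N_{i-1}\cap A^{10}$. We \emph{update} the state as follows.
\begin{enumerate}
\item[(U1)] Add to $D$ all the points $p_j$ that were defined.
\item[(U2)] For each $s\in S_i$ with $s^{-1}r\in N_i$, estimate $\kappa(s^{-1},r^{-1})$ to within $\lambda$. Call $s$ \emph{linked} if the estimate exceeds $\lambda$. For each linked $s$, add $p_{i-1}s$ to $X$.
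\item[(U3)] Add $r$ to $S_i$.
\end{enumerate}
If $s$ is linked, then $s^{-1}r\in A^4$ by \eqref{eq:support}, so $p_{i-1}s=z(s^{-1}r)^{-1}\in A^5$. Thus the condition $X\subseteq A^5$ is preserved.

\begin{lemma}[Few updates]\label{lem:updates}
Start from $D=X=\{1\}$ and $S_1=\dots=S_n=\emptyset$. If all estimates are accurate, then any sequence of updates has length at most
\[
L=2K^8\eta^{-2}+2K^{10}+2n^2K^{10}.
\]
\end{lemma}

\begin{proof}
We divide the updates into three types. An update has type 1 if some defined point $p_j$ has $\ell_D(p_j)>1$. By Lemmas~\ref{lem:leverage}(b) and~\ref{lem:sound}, there are at most $2K^8\eta^{-2}$ of these.

Consider any other update. By Lemma~\ref{lem:leverage}(a), each defined vector $\xi_j$ satisfies
\[
\|\xi_j-\Phi_{p_j}\|\le\|\xi_{j-1}-\Phi_{p_{j-1}}\|+2\eta ,
\]
and so $\|\xi_j-\Phi_{p_j}\|\le2n\eta$. Hence $\|\xi_j-U_s\xi_{j-1}\|\le4n\eta$, and step (3) does not reject. The rejection therefore happened in step (1) of stage $i$.

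Say that the update has type 2 if there is a linked element $s$. Then $(p_{i-1}s)^{-1}z=s^{-1}r\in N_i$, yet $s$ was not chosen. By Lemma~\ref{lem:sound}, $\kappa(p_{i-1}s,x)\le2\lambda$ for every $x$ in the current set $X$. The point $p_{i-1}s$ is now added to $X$. Choosing one such point from each update of type 2 gives a sequence as in Lemma~\ref{lem:packing}. So there are at most $2K^{10}$ updates of type 2.

The remaining updates have type 3. Assign to each of them its stage $i$, and a set $P\ni r$ from the covering of $N_{i-1}$ in the definition of a tower. Let $s$ be the element added in (U3) by an earlier update of type 3 with the same pair $(i,P)$. Then $s\in S_i$ and $s^{-1}r\in P^{-1}P\subseteq N_i$. Since $s$ is not linked, $\kappa(s^{-1},r^{-1})\le2\lambda$. Applying Lemma~\ref{lem:packing} to the inverses of these elements, we see that each of the at most $n^2$ pairs $(i,P)$ occurs at most $2K^{10}$ times.
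\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:freiman}]
Start from the state in Lemma~\ref{lem:updates}, and repeat the following for at most $L+1$ rounds.
\begin{enumerate}
\item Estimate the values of $\kappa$ that the current state requires, and build its circuit.
\item Run the circuit on $O(\eps^{-1}\log L)$ fresh samples from $A$.
\item If all are accepted, output the circuit. Otherwise, update the state with a rejected sample.
\end{enumerate}
An update adds at most $n+1$ elements to $D$, at most $|S_i|$ elements to $X$, and one element to $S_i$. So the state always has size $\poly(n,K)$. By Hoeffding's inequality, $\poly(n,K)$ samples and queries make all estimates in all rounds accurate with probability at least $5/6$.

In that event the algorithm outputs a circuit, by Lemma~\ref{lem:updates}, and the set $B$ that it accepts lies in $A^9$, by Lemma~\ref{lem:sound}. By a union bound over the rounds, the probability that a circuit rejecting more than an $\eps$ fraction of $A$ passes step (2) is at most $1/6$.

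For the last claim of the theorem, use the true values of $\kappa$, suitably rounded. Update with an arbitrary rejected element of $A$ for as long as one exists. By Lemma~\ref{lem:updates} this stops after at most $L$ updates, and then $A\subseteq B\subseteq A^9$.
\end{proof}

\begin{remark}
In an abelian group it suffices to assume that $|A+A|\le K|A|$. Draw $a\in A$ and apply the theorem to $A'=(A-a)\cup(a-A)$. By the Pl\"unnecke--Ruzsa inequality, $|A'+A'+A'|\le4K^3|A|$. Samples and queries for $A$ provide samples and queries for $A'$. After translating back, we obtain a membership circuit for a set of size $\poly(K)|A|$ that contains almost all of $A$.
\end{remark}

\subsection{Approximate polynomial maps}

We return to a group $G$ with efficient coordinates. For a map $\varphi:G\to\F_2^m$ and a random $k$-cube $(y_\omega)$, let
\[
\alpha_k(\varphi)=\Pr\Big[\sum_\omega\varphi(y_\omega)=0\Big].
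\]
On $\F_2^n$, we have $\alpha_k(\varphi)=1$ exactly when $\varphi$ has degree less than $k$. For $k=2$, PFR is equivalent to the statement that $\varphi$ agrees with an affine map on a fraction $\alpha_2(\varphi)^{O(1)}$ of its inputs. The following computational version holds in every degree.

\begin{theorem}[Approximate polynomial maps]\label{thm:maps}
Given query access to $\varphi:G\to\F_2^m$, one can find in time $(nm/\eps)^{O_k(1)}$ a circuit $\psi:G\to\F_2^m$ such that, with probability at least $2/3$,
\[
\Pr_{z\in G}[\psi(z)=\varphi(z)]\ge\alpha_k(\varphi)-\eps .
\]
\end{theorem}

We use the Goldreich--Levin algorithm in the following form \cite{GL,KM}. Given query access to a 1-bounded function $H$ on $\F_2^m$, it runs in time $\poly(m/\theta)$. With probability at least $1-\theta$, it outputs a list that contains every $b$ with $|\widehat H(b)|\ge\theta$, together with an estimate of $\widehat H(b)$ to within $\theta$ for each $b$ in the list.

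\begin{proof}
Let $\theta=\eps/10$, and put $f_\zeta=(-1)^{\zeta\cdot\varphi}$ for $\zeta\in\F_2^m$. Let $\mu_z$ be the law of $\sum_{\omega\ne0}\varphi(y_\omega)$ conditioned on $y_0=z$. Then
\[
\D_kf_\zeta(z)=\sum_b\mu_z(b)(-1)^{\zeta\cdot b},\qquad\E_z\,\mu_z(\varphi(z))=\alpha_k(\varphi).
\]
Draw $\lceil\theta^{-4}\rceil$ independent seeds for the learner of order $k$ and accuracy $\theta^2$, and store the values of $\varphi$ at all their query points. The queries do not depend on the function being learned, so these values determine the tables of every $f_\zeta$. Let $H_z(\zeta)$ be the average, over the seeds, of the output on $f_\zeta$ at the point $z$. It can be computed in polynomial time from $z$, $\zeta$ and the stored data.

By Theorem~\ref{thm:dual} and a variance bound, the expectation of $|H_z(\zeta)-\D_kf_\zeta(z)|$ over the seeds, $z$ and $\zeta$ is at most $2\theta^2$. By Markov's inequality, with probability at least $1-2\theta$ over the seeds and $z$, we have
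\[
|\widehat{H_z}(b)-\mu_z(b)|\le\theta\qquad\text{for all }b\in\F_2^m .
\]
On input $z$, run the Goldreich--Levin algorithm on $H_z$. For $b$ in the list, let $\pi_b$ be the positive part of the estimate minus $2\theta$. Put $\pi_b=0$ for all other $b$. With probability at least $1-3\theta$ overall,
\[
\mu_z(b)-4\theta\le\pi_b\le\mu_z(b)\qquad\text{for all }b .
\]
If $\sum_b\pi_b\le1$, return each $b$ with probability $\pi_b$, and return $0$ with the remaining probability. Otherwise return $0$.

The returned value equals $\varphi(z)$ with probability at least $\alpha_k(\varphi)-7\theta$. Fixing all the random choices gives a circuit. Its agreement with $\varphi$ is at least $\alpha_k(\varphi)-8\theta$ with probability at least $\theta$. Generate $O(1/\theta)$ such circuits, estimate their agreements to within $\theta$, and output the best one.
\end{proof}

\end{document}
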